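\documentclass[reqno,11pt]{amsart}

\usepackage{tikz}
\usetikzlibrary{arrows.meta,positioning}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[left=2.5cm,right=2.5cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
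\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Minimal time for bilinear Schr\"odinger equations]
{Minimal time and small-time controllability of bilinear Schr\"odinger
equations with general drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a universal factor smaller than $1.79$, the minimal time
needed to steer a bilinear Schr\"odinger equation approximately between two
given states, whenever its potentials control phases. The drift belongs to a
class containing all symmetric Markov generators, all real semibounded operators
with core $C_c^\infty$, and all real symmetric matrices. The minimal time lies
between the best speed limit given by monotone observables and Grothendieck's
constant times that limit. As a consequence, finitely many potentials can give
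small-time global approximate controllability if and only if no nonconstant
function has a bounded commutator with the drift. One H\"older potential then
suffices. This yields small-time controllability for measurable elliptic
coefficients, sub-Laplacians, quantum graphs and fractals, and we obtain the
sharp threshold $\sigma>1/2$ for $(-\Delta)^\sigma$. The proof combines a
regularized value function with Grothendieck's theorem and convex duality.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X$ be a metric space with a Polish topology and a nonzero $\sigma$-finite
Borel measure $\mu$. Let $H$ be a self-adjoint operator on
$L^2:=L^2(X,\mu;\C)$ which is bounded from below. This paper concerns the system
\begin{equation}\label{eq:Sch}
\begin{cases}
i\partial_t\psi(t)=\Big(H+\displaystyle\sum_{j=1}^m u_j(t)W_j\Big)\psi(t),
&t\in(0,T),\\
\psi(0)=\psi_0,
\end{cases}
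\end{equation}
with potentials $W_j\in L^\infty(X,\R)$ and real, piecewise constant controls
$u_j$. We call $H$ the drift, and write $U_t:=e^{-itH}$. States are elements of
the unit sphere $\S_X$ of $L^2$, and $\psi(t;\psi_0,u)$ denotes the solution.
For $\psi_0,\psi_1\in\S_X$ and $\eps>0$, set
\[
T_\eps(\psi_0,\psi_1):=\inf\{T\ge0:\ \|\psi(T;\psi_0,u)-\psi_1\|<\eps
\text{ for some }u\},\qquad
T_{\min}:=\sup_{\eps>0}T_\eps\in[0,\infty].
\]
Our goal is to compute the minimal time $T_{\min}$ from the drift, and in
particular to decide when it vanishes.

\subsection{Literature review}
Approximate controllability in large time holds under general spectral
conditions \cite{CMSB09}. Much less is known about the time it takes. Agrachev
and Chambrion \cite{AC06} estimated it for single-input systems on compact Lie
groups. Beauchard, Coron and Teismann \cite{BCT14} showed that it can be
positive for Schr\"odinger PDEs, and described an estimate in that setting as a
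widely open problem; see also \cite{BCS13}. Boussa\"id, Caponigro and Chambrion
\cite{BCC12} gave an example with zero minimal time, whose drift is
$(-\Delta)^\sigma$ on the circle with $\sigma>5/2$. They pointed out the lack of
a criterion for this property.

Recent positive results have two steps. First, a saturation argument produces
all multiplications by phases in small time \cite{DN25,CP23}. Then, following
Beauchard and Pozzoli \cite{BP25}, phases are used to generate transport along
gradient flows, which moves the modulus. This was carried out on tori and
Euclidean spaces in \cite{BP25}, with magnetic fields in \cite{Poz26}, and for
the KdV--Schr\"odinger equation in \cite{BDP26a}. Parada \cite{Par26} performed
the first step on compact normal homogeneous spaces and, using \cite{KMP26}, the
second on all closed connected manifolds. Buffe, Duca and Parada \cite{BDP26}
constructed finite saturating families on every such manifold. The second step
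needs smooth flows. It has no counterpart for measurable coefficients or
fractals, and it gives no information when the minimal time is positive.
\medskip

\noindent This leaves two questions. \emph{For which drifts can finitely many
potentials give small-time controllability? For the other drifts, what is the
minimal time?} For a large class of drifts we answer the first, and we answer
the second up to a universal factor when the potentials control phases.
\medskip

\noindent Lower bounds of the kind we use are classical. They go back to
Mandelstam and Tamm \cite{MT45} and to the propagation observables of scattering
theory \cite{HSS99}; see \cite{WB25} for finite-dimensional control. The closest
converse known to us is the tightness of the adversary bound in quantum query
complexity \cite{BSS03,LMRSS11,BY23}. Yolcu \cite{Yol22} formulated it as a
result on optimal control, in finite dimension and discrete time, with the same
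dependence on $\eps$ as in \eqref{eq:main-d} below. In those works the
controller has an auxiliary register of arbitrary size, which makes the problem
convex. The duality argument of Section~\ref{sec:time} is modelled on theirs.
Equation \eqref{eq:Sch} has no such register, and our main task is to show that
removing it costs only a universal factor, even for unbounded drifts.

\subsection{Main results}
A \emph{phase} is a measurable function $z:X\to\C$ with $|z|=1$.

\begin{definition}[$L^2$-STAC and control of phases]
Equation \eqref{eq:Sch} is \emph{$L^2$-STAC} (small-time globally approximately
controllable) if $T_{\min}=0$ on $\S_X\times\S_X$. It \emph{controls phases} if
$T_{\min}(\psi,z\psi)=0$ for every state $\psi$ and every phase $z$.
\end{definition}

In \cite{BP25,Par26} phases are controlled up to a constant factor. This makes
no difference once $1$ is among the potentials.

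We say that $H$ is \emph{real} if it commutes with complex conjugation. Let
$\cQ$ be its form domain and $\Sigma_n$ the unit sphere of $\C^n$. We write a
tuple $\Psi=(h_1,\dots,h_n)\in(L^2)^n$ as $\Psi=aZ$, where
$a=|\Psi|:=(\sum_k|h_k|^2)^{1/2}$ and $Z:X\to\Sigma_n$.

\begin{definition}[Admissible drift]
The tuple $\Psi=aZ$ is \emph{tame} if $F(Z)a\in\cQ$ for all
$F\in C^\infty(\Sigma_n,\C)$. The drift is \emph{admissible} if it is real and,
for all $n$ and $\Psi\in D(H)^n$, the tuple $(\Psi,0)$ is a limit of tame tuples
in the graph norm of $D(H)^{n+1}$.
\end{definition}

By Proposition~\ref{prop:admissible}, a real drift is admissible if $e^{-tH}$
preserves positivity, or if $X$ is a manifold and $C_c^\infty(X)$ is a core.
Admissibility is stable under bounded real perturbations, so it also holds for
every real symmetric matrix.

\begin{definition}[Barrier]
A \emph{barrier} of duration $T>0$ between $\psi_0$ and $\psi_1$ is a family
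$(f_t)_{0\le t\le T}$ of measurable functions $X\to[0,1]$ such that, as
operators,
\begin{equation}\label{eq:barrier}
U_{t-s}^*f_tU_{t-s}\le f_s,\qquad 0\le s\le t\le T,
\end{equation}
and whose \emph{gap} $\int f_T|\psi_1|^2-\int f_0|\psi_0|^2$ is positive. We let
$\Theta_H(\psi_0,\psi_1)$ be the supremum of the durations of barriers, and $0$
if there is none.
\end{definition}

Condition \eqref{eq:barrier} is the integrated form of the linear inequality
$\partial_tf_t+i[H,f_t]\le0$. Thus $\Theta_H$ is defined by a convex problem in
which no control appears. Its stationary counterpart is the spectral distance of
Connes \cite{Con89},
\[
d_H(\psi_0,\psi_1):=\sup\Big\{\int f\,(|\psi_1|^2-|\psi_0|^2):\
f\in L^\infty(X,\R),\ \|[H,f]\|\le1\Big\}.
\]
Here $\|[H,f]\|:=\sup_{t>0}t^{-1}\|U_t^*fU_t-f\|$. This number is finite exactly
when $f$ preserves $D(H)$ and $Hf-fH$ is bounded, and it is then the norm of that
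operator \cite[Proposition~3.2.55]{BR87}. Finally, $K_G<1.783$ denotes the real
Grothendieck constant.

\begin{theorem}[Minimal time]\label{thm:time}
Let $H$ be admissible, and assume that \eqref{eq:Sch} controls phases. Then, for
all $\psi_0,\psi_1\in\S_X$,
\begin{equation}\label{eq:main}
\Theta_H(\psi_0,\psi_1)\le T_{\min}(\psi_0,\psi_1)
\le K_G\,\Theta_H(\psi_0,\psi_1).
\end{equation}
Moreover, for every $\eps>0$,
\begin{equation}\label{eq:main-d}
\frac{\eps^2}{16K_G}\,T_\eps(\psi_0,\psi_1)\le d_H(\psi_0,\psi_1)
\le T_{\min}(\psi_0,\psi_1).
\end{equation}
\end{theorem}

Some factor is unavoidable in \eqref{eq:main}: the constant $K_G$ cannot be
replaced by a number smaller than $4/\pi$ (Proposition~\ref{prop:sharp}). For
matrices, Theorem~\ref{thm:time} gives bounds that do not depend on the
dimension, and to our knowledge this case is already new.

Control of phases can always be arranged with one potential, if we do not ask
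for it to be smooth. Fix $\alpha\in(0,1)$, and let $\lip_\alpha(X)$ be the
closure of the bounded real Lipschitz functions in the Banach space of bounded
$\alpha$-H\"older functions.

\begin{proposition}[One potential]\label{prop:one}
There is a residual set $\mathcal W_X\subset\lip_\alpha(X)$ such that
\eqref{eq:Sch}, with $m=1$ and $W_1\in\mathcal W_X$, controls phases for every
drift.
\end{proposition}

\begin{theorem}[Criterion for small-time controllability]\label{thm:criterion}
For an admissible drift $H$, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item Equation \eqref{eq:Sch} is $L^2$-STAC for some finite family of
potentials.
\item Every $f\in L^\infty(X,\R)$ with $\|[H,f]\|<\infty$ is constant.
\item Equation \eqref{eq:Sch} is $L^2$-STAC whenever it controls phases.
\item Equation \eqref{eq:Sch} is $L^2$-STAC for $m=1$ and every
$W_1\in\mathcal W_X$.
\end{enumerate}
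\end{theorem}

We call $H$ \emph{local} if $\langle Hh,h'\rangle=0$ for all $h,h'\in D(H)$ with
$hh'=0$ a.e. We call it \emph{irreducible} if no nonconstant indicator function
commutes with the group $(U_t)$.

\begin{theorem}[Local drifts and drifts of order greater than one]
\label{thm:local}
Assume that \eqref{eq:Sch} controls phases. It is $L^2$-STAC in each of the
following cases.
\begin{enumerate}[\rm(a)]
\item $H$ is admissible, local and irreducible.
\item $X$ is a connected manifold without boundary, $\mu$ has a smooth positive
density, and $C_c^\infty(X)\subset\cQ\subset H^\sigma_{\rm loc}(X)$ for some
$\sigma>1/2$. Here $H$ need not be real.
\end{enumerate}
\end{theorem}

Each case contains \cite[Proposition~1.1]{Par26}, which treats $-\Delta_g+V$ on
a closed manifold.

\begin{corollary}[Global control with one potential]\label{cor:examples}
Let $H=H_0+V$ with $V\in L^\infty(X,\R)$, let $m=1$ and $W_1\in\mathcal W_X$.
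Then \eqref{eq:Sch} is $L^2$-STAC if $H_0$ is
\begin{enumerate}[\rm(a)]
\item the operator associated with an irreducible, regular, local Dirichlet
form;
\item the magnetic Laplacian, with form core $C_c^\infty$ and a locally bounded
vector potential, on a connected Riemannian manifold;
\item $(-\Delta_g)^\sigma$ with $\sigma>1/2$, on a closed connected manifold of
positive dimension.
\end{enumerate}
If $0<\sigma\le1/2$ in {\rm(c)}, no finite family of potentials gives
$L^2$-STAC.
\end{corollary}

Case (a) includes uniformly elliptic divergence-form operators with bounded
measurable real symmetric coefficients and Dirichlet conditions on any connected
open set. It also includes H\"ormander sub-Laplacians on connected manifolds,
Kirchhoff Laplacians on finite connected metric graphs, and the Laplacian of the
Sierpi\'nski gasket.

These results have three limits. The upper bounds say nothing about potentials
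that fail to control phases. The potential of Proposition~\ref{prop:one} is only
H\"older, while the larger families of \cite{Par26,BDP26} are smooth. Finally,
the proofs do not exhibit the controls.

\subsection{Heuristic ideas}
If $\psi_1$ cannot be reached quickly from $\psi_0$, a value function $\Phi$
separates the two states and grows at a rate at most $\lambda$ along the free
evolution. Since phases cost no time, $\Phi$ depends only on $|\psi|$. After
regularization its gradient is therefore $2w\psi$, for a real function $w$
determined by $|\psi|$, and
\begin{equation}\label{eq:heur}
\langle i[H,w]za,za\rangle\le\lambda
\qquad\text{for every phase }z,\text{ where }a=|\psi|.
\end{equation}
The left-hand side is the Poisson bracket of $\Phi$ with the energy, so it can
be read in the other direction: the energy of $e^{i\kappa w}\psi$ grows at most
linearly in $\kappa$. For $(-\Delta)^\sigma$ and a smooth nonconstant $w$, that
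energy grows like $\kappa^{2\sigma}$. This explains the threshold $1/2$.

For a general drift we need an observable that does not depend on the state. If
$H$ is a real matrix, \eqref{eq:heur} bounds a real bilinear form on vectors of
signs. Grothendieck's inequality then extends the bound to unit vectors $z(x)$
of any dimension, with the factor $K_G$. So $\Phi$ also grows slowly along
vector-valued solutions. The densities of such solutions form a convex cone, and
a separation argument produces a barrier. For unbounded $H$, signs have infinite
energy and cannot be used directly. We get around this with phases that
oscillate rapidly as functions of $w$, whose energy is controlled by the linear
bound. Figure~\ref{fig:map} summarizes the argument.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[node distance=7mm and 8mm,
box/.style={draw,rounded corners=1mm,align=center,text width=3.9cm,
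minimum height=12mm,font=\small},
arr/.style={-{Latex[length=2mm]}}]
\node[box] (a) {Value function\\ Lemma~\ref{lem:value}};
\node[box,right=of a] (b) {Linear energy growth\\ Lemma~\ref{lem:energy}};
\node[box,right=of b] (c) {Order greater than one\\ Theorem~\ref{thm:local}(b)};
\node[box,below=of a] (d) {Vector-valued bound\\ Proposition~\ref{prop:vector}};
\node[box,right=of d] (e) {Minimal time\\ Theorem~\ref{thm:time}};
\node[box,right=of e] (f) {Criterion, local drifts\\
Theorems~\ref{thm:criterion}, \ref{thm:local}(a)};
\draw[arr] (a)--(b); \draw[arr] (b)--(c); \draw[arr] (b)--(d);
\draw[arr] (d)--(e); \draw[arr] (e)--(f);
\end{tikzpicture}
\caption{Structure of the proof.}\label{fig:map}
\end{figure}

\section{Preliminaries}

Scalar products are linear in the first argument. We fix $c\in\R$ with
$A:=H+c\ge1$ and let $\cE$ be the closed form of $A$, which is a Hilbert scalar
product on $\cQ$. We write $\cE(\phi):=\cE(\phi,\phi)$, and $\cE(\phi):=\infty$
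for $\phi\notin\cQ$. This function is lower semicontinuous on $L^2$. If $H$ is
real, then $\overline{U_t\phi}=U_{-t}\bar\phi$ and $\cE(\bar\phi)=\cE(\phi)$.

\subsection{Control of phases}
A \emph{word} is a product $S=z_kU_{t_k}\cdots z_1U_{t_1}z_0$, where $k\ge0$,
the $z_j$ are phases and $t_j\ge0$. Its duration is $|S|:=\sum_jt_j$. Suppose
that \eqref{eq:Sch} controls phases. Propagators are unitary, so errors add when
controls are concatenated. Hence, for every $\delta>0$, some control of duration
at most $|S|+\delta$ steers $\psi_0$ to within $\delta$ of $S\psi_0$. It follows
that
\begin{equation}\label{eq:words}
|S|<T_\eps(\psi_0,\psi_1)\quad\Longrightarrow\quad
\Re\langle S\psi_0,\psi_1\rangle\le1-\eps^2/2.
\end{equation}

Proposition~\ref{prop:one} is an adaptation of Kaufman's category construction
of Kronecker sets \cite{Kau67}.

\begin{proof}[Proof of Proposition~\ref{prop:one}]
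Let $\nu$ be a probability measure equivalent to $\mu$, and let $(\varphi_j)$ be
a sequence of bounded Lipschitz functions that is dense in $L^2(\nu;\R)$. The
sets
\[
O_{j,k}:=\{W\in\lip_\alpha(X):\
\|e^{i\kappa W}-e^{i\varphi_j}\|_{L^2(\nu)}<1/k\text{ for some }\kappa>0\}
\]
are open. To prove that they are dense, let $W_0$ be bounded and Lipschitz, and
let $\ell$ be a $2\pi$-periodic Lipschitz function with $\ell(r)=r$ on
$[0,2\pi-\delta]$. For $\gamma\in[0,2\pi]$, put
\[
W:=W_0+\kappa^{-1}\big(\ell(\varphi_j-\kappa W_0+\gamma)-\gamma\big).
\]
Then $e^{i\kappa W}=e^{i\varphi_j}$, except where
$\varphi_j-\kappa W_0+\gamma\in(-\delta,0)$ modulo $2\pi$. By Fubini's theorem,
we can choose $\gamma$ so that this set has $\nu$-measure at most
$\delta/(2\pi)$. Thus $W\in O_{j,k}$ if $\delta$ is small in terms of $k$. As
$\kappa\to\infty$, the function $W-W_0$ tends uniformly to $0$ and has bounded
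Lipschitz constant. By interpolation it tends to $0$ in $\lip_\alpha(X)$.

Set $\mathcal W_X:=\bigcap_{j,k}O_{j,k}$. If $W\in\mathcal W_X$, every phase is
a strong limit of operators $e^{i\kappa W}$. The constant control
$-\kappa/\delta$ on $[0,\delta]$ has propagator $e^{-i(\delta H-\kappa W)}$.
This tends strongly to $e^{i\kappa W}$ as $\delta\to0$, because the generators
converge on the common core $D(H)$.
\end{proof}

\subsection{Barriers and commutators}
The next lemma holds for arbitrary potentials.

\begin{lemma}\label{lem:barrier}
Let $H$ be real. If there is a barrier $(f_t)$ of duration $T$ and gap $g$
between $\psi_0$ and $\psi_1$, then $f_t\le f_s$ a.e.\ for $s\le t$, and
\[
T_g(\psi_0,\psi_1)\ge T,\qquad d_H(\psi_0,\psi_1)\ge gT.
\]
Moreover, $d_H\le\Theta_H\le T_{\min}$ on $\S_X\times\S_X$.
\end{lemma}

\begin{proof}
Let $r=(t-s)/2$. Condition \eqref{eq:barrier} gives $f_t\le U_rf_{s+r}U_r^*$,
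and its complex conjugate gives $U_rf_{s+r}U_r^*\le f_s$. So $f_t\le f_s$.

The quantity $\int f_t|\psi(t)|^2$ does not increase under the free evolution
and is unchanged by phases. By the Trotter formula, it is nonincreasing along
every solution of \eqref{eq:Sch}. For $t\le T$ we obtain
$\int f_T|\psi(t)|^2\le\int f_0|\psi_0|^2$, and therefore
\[
g\le\int f_T\big(|\psi_1|^2-|\psi(t)|^2\big)
\le\tfrac12\big\||\psi_1|^2-|\psi(t)|^2\big\|_{L^1}\le\|\psi_1-\psi(t)\|.
\]
This proves $T_g\ge T$, and hence $\Theta_H\le T_{\min}$.

Let $f:=T^{-1}\int_0^Tf_t\,dt$, as a weak$^*$ integral. Using
\eqref{eq:barrier} for $t\ge r$ and $f_t\le1$ for $t<r$, we get
$U_r^*fU_r\le f+r/T$ for all $r>0$. The complex conjugate of this inequality is
equivalent to $f\le U_r^*fU_r+r/T$. Thus $\|[H,f]\|\le1/T$. Since
$f_T\le f\le f_0$, we have $\int f(|\psi_1|^2-|\psi_0|^2)\ge g$, so
$d_H\ge gT$.

Finally, suppose that $\|[H,f]\|\le1$ and
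$0<T<\int f(|\psi_1|^2-|\psi_0|^2)$. After an increasing affine change of
values, $f_t:=f-t$ is a barrier of duration $T$. So $d_H\le\Theta_H$.
\end{proof}

\subsection{Two classical theorems}

\begin{theorem}[Moreau {\cite{Mor65}}]\label{thm:Moreau}
Let $\Lambda$ be a continuous convex function on a real Hilbert space, and set
$\Phi(\psi):=\inf_\eta\{\Lambda(\eta)+\|\psi-\eta\|^2\}$. Then $\Phi$ is convex
and $C^1$, and $\cG:=\frac12\nabla\Phi$ satisfies
$\|\cG\psi-\cG\phi\|^2\le\langle\cG\psi-\cG\phi,\psi-\phi\rangle$. In particular
$\cG$ is $1$-Lipschitz.
\end{theorem}

\begin{theorem}[Grothendieck, see {\cite[Theorem~2.1]{Pis12}}]\label{thm:GT}
Let $\Sigma$ be a compact space and $\beta$ a bounded bilinear form on
$C(\Sigma,\R)$. There are probability measures $\pi_1,\pi_2$ on $\Sigma$ such
that
\[
|\beta(F,G)|\le K_G\|\beta\|\,\|F\|_{L^2(\pi_1)}\|G\|_{L^2(\pi_2)},
\qquad F,G\in C(\Sigma,\R).
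\]
\end{theorem}

\section{A differentiable value function}\label{sec:value}

In this section and the next, we assume that \eqref{eq:Sch} controls phases. We
fix $\psi_0,\psi_1\in\S_X$, $\eps>0$ and a real number $\tau$ with
\[
0<\tau\le T_\eps(\psi_0,\psi_1),\qquad\text{and set}\quad
\lambda:=\frac{\eps^2}{4\tau}.
\]
With $S$ ranging over all words, define
\[
\Lambda(\eta):=\sup_S\big\{\Re\langle S\eta,\psi_1\rangle-\lambda|S|\big\},
\qquad
\Phi(\psi):=\inf_{\eta\in L^2}\big\{\Lambda(\eta)+\|\psi-\eta\|^2\big\}.
\]
The function $\Lambda$ is finite, convex and $1$-Lipschitz. So
Theorem~\ref{thm:Moreau} applies, for the scalar product
$\Re\langle\cdot,\cdot\rangle$. We keep the notation $\cG=\frac12\nabla\Phi$.

\begin{lemma}\label{lem:value}
The value $\Phi(\psi)$ depends only on $|\psi|$, and
\begin{equation}\label{eq:sep}
\Phi(\psi_1)-\Phi(\psi_0)\ge\lambda\tau.
\end{equation}
For each $a\ge0$ in $L^2$ there is a measurable $w_a:X\to[0,1]$ such that
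$\cG\psi=w_a\psi$ whenever $|\psi|=a$. Moreover,
\begin{equation}\label{eq:HJ}
2\Im\langle A\psi,\cG\psi\rangle=2\Im\langle H\psi,\cG\psi\rangle\le\lambda,
\qquad\psi\in D(H),
\end{equation}
and, for $a,b\ge0$ in $L^2$,
\begin{equation}\label{eq:Taylor}
\Big|\Phi(b)-\Phi(a)-\int w_a(b^2-a^2)\Big|\le\|b-a\|^2,\qquad
\Phi(b)-\Phi(a)\le\int(b^2-a^2)^+.
\end{equation}
\end{lemma}

\begin{proof}
If $S$ is a word, so are $Sz$ and $SU_t$, for a phase $z$ and $t\ge0$. Hence
$\Lambda(z\eta)=\Lambda(\eta)$ and $\Lambda(U_t\eta)\le\Lambda(\eta)+\lambda t$.
Since $z$ and $U_t$ are unitary, $\Phi$ inherits both properties.

From $\Lambda(\eta)\ge\Re\langle\eta,\psi_1\rangle$ we get
$\Phi(\psi_1)\ge3/4$. Separating the words with $|S|<\tau$ from the others and
using \eqref{eq:words}, we get
\[
\Phi(\psi_0)\le\Lambda(\psi_0/2)+\tfrac14
\le\tfrac34-\min\{\eps^2/4,\lambda\tau\}=\tfrac34-\lambda\tau.
\]
This is \eqref{eq:sep}.

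Multiplication by a phase and complex conjugation are real-linear isometries
preserving $\Phi$, so they commute with $\cG$. In particular $\cG a$ is real.
Apply the inequality of Theorem~\ref{thm:Moreau} to $a$ and
$(1-2\cdot\mathbf 1_E)a$. It gives $\int_E(\cG a)^2\le\int_Ea\,\cG a$ for every
measurable $E$, and thus $0\le\cG a\le a$. We set $w_a:=\cG a/a$, with $w_a:=0$
where $a=0$. Differentiating $\Phi(U_t\psi)\le\Phi(\psi)+\lambda t$ at $t=0$
gives \eqref{eq:HJ}; the equality there holds because
$\langle\psi,\cG\psi\rangle$ is real.

Since $\Phi$ is convex and $\cG$ is $1$-Lipschitz,
\[
0\le\Phi(b)-\Phi(a)-2\int w_a\,a(b-a)\le\|b-a\|^2.
\]
The first inequality in \eqref{eq:Taylor} follows, as
$2a(b-a)=b^2-a^2-(b-a)^2$. For the second, let $a_r:=(1-r)a+rb$ and integrate
$\frac{d}{dr}\Phi(a_r)\le2\int a_r(b-a)^+$ over $r\in[0,1]$.
\end{proof}

So far $w_a$ is only measurable. All the regularity that we need comes from the
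following lemma.

\begin{lemma}[Linear energy growth]\label{lem:energy}
Let $\psi\in\cQ$ and $w=w_{|\psi|}$. For every $\kappa\ge0$,
\begin{equation}\label{eq:energy}
\cE(e^{i\kappa w}\psi)\le\cE(\psi)+\lambda|\kappa|.
\end{equation}
If $H$ is real, this holds for every $\kappa\in\R$.
\end{lemma}

\begin{proof}
For $s>0$, let $A_s:=A(1+sA)^{-1}$. Given $\phi\in L^2$, the vector
$\phi_s:=(1+sA)^{-1}\phi$ lies in $D(H)$, with $A\phi_s=A_s\phi$ and
$\phi-\phi_s=sA_s\phi$. Applying \eqref{eq:HJ} to $\phi_s$ and using that $\cG$
is $1$-Lipschitz, we find
\[
2\Im\langle A_s\phi,\cG\phi\rangle\le\lambda+2s\|A_s\phi\|^2.
\]
By the spectral theorem, $s\|A_s\phi\|^2\le\langle A_s\phi,\phi\rangle$, and
$\langle A_s\phi,\phi\rangle$ increases to $\cE(\phi)$ as $s\downarrow0$. If
$\phi\in\cQ$, then also $s\|A_s\phi\|^2\to0$.

Let $\psi^\kappa:=e^{i\kappa w}\psi$ and
$e_s(\kappa):=\langle A_s\psi^\kappa,\psi^\kappa\rangle$. Since
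$|\psi^\kappa|=|\psi|$, we have $\cG\psi^\kappa=w\psi^\kappa$. Therefore
\begin{equation}\label{eq:Gronwall}
e_s'(\kappa)=2\Im\langle A_s\psi^\kappa,w\psi^\kappa\rangle
\le\lambda+2s\|A_s\psi^\kappa\|^2\le\lambda+2e_s(\kappa).
\end{equation}
Gronwall's lemma gives $e_s(\kappa)\le(\cE(\psi)+\lambda/2)e^{2\kappa}$ for
$\kappa\ge0$, uniformly in $s$. So $\psi^\kappa\in\cQ$. We now integrate the
first inequality in \eqref{eq:Gronwall} and let $s\to0$. By dominated
convergence we obtain \eqref{eq:energy}. For real $H$ and negative $\kappa$,
apply the result to $\bar\psi$.
\end{proof}

\section{From scalar to vector-valued wave functions}\label{sec:vector}

We now extend \eqref{eq:HJ} to tuples. The result can be seen as an
infinitesimal version of Krivine's theorem that bounded operators between Banach
lattices have $\ell^2$-valued extensions; see \cite{Pis12}. The M\"obius map in
Step~2 is borrowed from a classical proof of the Russo--Dye theorem.

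\begin{lemma}\label{lem:GT}
Let $H$ be real, let $\Psi=(h_1,\dots,h_n)=aZ\in D(H)^n$ be tame, and let
$w=w_a$. Then
\begin{equation}\label{eq:GT}
2\sum_{k=1}^n\Im\langle Hh_k,wh_k\rangle\le K_G\lambda.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the commutator form.} Let $\cV$ be the space of $\phi\in L^2$ for
which
\[
[\phi]:=\sup_{\kappa\in\R}\,(1+|\kappa|)^{-1/2}\,\cE(e^{i\kappa w}\phi)^{1/2}
\]
is finite. This norm dominates the $L^2$ norm and is lower semicontinuous on
$L^2$, so $\cV$ is a Banach space. Also
$[e^{iRw}\phi]\le(1+|R|)^{1/2}[\phi]$ for $R\in\R$.

Let $\phi\in\cV$. The map $\kappa\mapsto e^{i\kappa w}\phi$ is weakly continuous
in $\cQ$. If $\chi(r)=\int\hat\chi(\kappa)e^{i\kappa r}d\kappa$ is a Schwartz
function, then $\chi(w)\phi=\int\hat\chi(\kappa)e^{i\kappa w}\phi\,d\kappa$, so
\[
\cE(\chi(w)\phi)^{1/2}
\le[\phi]\int|\hat\chi(\kappa)|(1+|\kappa|)^{1/2}\,d\kappa.
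\]
Let $\chi_0\in C_c^\infty(\R)$ equal $1$ on $[0,1]$. Taking
$\chi(r)=r\chi_0(r)$ shows that $\cE(w\phi)^{1/2}\le C[\phi]$. Taking
$\chi(r)=e^{i\kappa r}\chi_0(r)$, which depends smoothly on $\kappa$ in the
Schwartz space, shows that $\kappa\mapsto e^{i\kappa w}\phi$ is smooth with
values in $\cQ$. Consequently $q(\phi):=2\Im\cE(\phi,w\phi)$ is the quadratic
form of a bounded Hermitian form on $\cV$, and
\begin{equation}\label{eq:derivative}
q(e^{i\kappa w}\phi)=\frac{d}{d\kappa}\cE(e^{i\kappa w}\phi).
\end{equation}
By Lemma~\ref{lem:energy} and \eqref{eq:derivative}, for every phase $z$,
\begin{equation}\label{eq:phases}
za\in\cQ\quad\Longrightarrow\quad za\in\cV\ \text{ and }\ |q(za)|\le\lambda.
\end{equation}

For $F\in C^\infty(\Sigma_n,\C)$, put $JF:=F(Z)a$. We can write
$F=2\|F\|_\infty(\cos\theta_1+i\cos\theta_2)$ with smooth real
$\theta_1,\theta_2$. So $F$ is $\|F\|_\infty$ times a sum of four smooth
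functions of modulus one. Since $\Psi$ is tame, Lemma~\ref{lem:energy} applies
to their images under $J$. Thus $JF\in\cV$ and
\begin{equation}\label{eq:limsup}
\limsup_{\kappa\to\infty}\kappa^{-1}\cE(e^{i\kappa w}JF)
\le16\lambda\|F\|_\infty^2.
\end{equation}
The map $J$ is continuous into $L^2$. By the closed graph theorem, there are $C$
and $p$ such that $[JF]\le C\|F\|_{C^p}$.
\smallskip

\emph{Step 2: a bound in the uniform norm.} Let $F$ be smooth with
$\|F\|_\infty\le1/2$. For $k\ge1$, set $F_k:=(1-|F|^2)(-\bar F)^{k-1}$ and
$\phi_k:=JF_k$. Then $\|F_k\|_\infty\le2^{1-k}$ and
$[\phi_k]\le C_F\,k^p2^{-k}$. For $R,\gamma\in\R$, the function
\[
z:=\frac{F(Z)+e^{i(Rw+\gamma)}}{1+\overline{F(Z)}\,e^{i(Rw+\gamma)}}
\]
is a phase, and
\[
za=JF+\sum_{k\ge1}e^{ik\gamma}e^{ikRw}\phi_k.
\]
The series converges absolutely in $\cV$, locally uniformly in $(R,\gamma)$. So
\eqref{eq:phases} applies. Averaging over $\gamma\in[0,2\pi]$ removes the cross
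terms and leaves
\[
\Big|q(JF)+\sum_{k\ge1}q(e^{ikRw}\phi_k)\Big|\le\lambda.
\]
Next we average over $R\in[0,R_0]$. By \eqref{eq:derivative},
\[
|q(JF)|\le\lambda+\sum_{k\ge1}
\frac{|\cE(e^{ikR_0w}\phi_k)-\cE(\phi_k)|}{kR_0}.
\]
For $R_0\ge1$, the $k$th term is at most $2[\phi_k]^2$, which is summable. By
\eqref{eq:limsup}, its upper limit as $R_0\to\infty$ is at most
$16\lambda\cdot4^{1-k}$. We conclude that
\begin{equation}\label{eq:crude}
|q(JF)|\le23\lambda\qquad\text{whenever }\|F\|_\infty\le1/2.
\end{equation}

\emph{Step 3: the constant.} For real $F,G\in C^\infty(\Sigma_n)$, define
\[
\beta(F,G):=\cE(JG,wJF)-\cE(JF,wJG).
\]
Since $H$ is real, $\beta$ is a real antisymmetric bilinear form, and
$q(J(F+iG))=2\beta(F,G)$. By \eqref{eq:crude}, $\beta$ extends to a bounded form
on $C(\Sigma_n,\R)$. Let $\pi_1,\pi_2$ be given by Theorem~\ref{thm:GT}. Then
$\beta$ extends continuously to $L^2(\pi_1+\pi_2;\R)$.

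By \eqref{eq:phases}, we have $2|\beta(\cos\theta,\sin\theta)|\le\lambda$ for
smooth real $\theta$. By density in $L^2(\pi_1+\pi_2;\R)$, this holds for all
bounded Borel $\theta$. If $\varsigma,\varsigma'$ are Borel functions with
values $\pm1$, then $(\varsigma+i\varsigma')/\sqrt2=e^{i\theta}$ for such a
$\theta$. Hence $|\beta(\varsigma,\varsigma')|\le\lambda$. A function $F$ with
values in $[-1,1]$ is the average $\frac12\int_{-1}^1\sgn(F-r)\,dr$ of such
signs, where $\sgn0:=1$. It follows that $\|\beta\|\le\lambda$.

Let $x_k+iy_k$ be the complex coordinates on $\Sigma_n$, so that
$h_k=J(x_k+iy_k)$. The left-hand side of \eqref{eq:GT} equals
\begin{align*}
\sum_kq(h_k)&=\sum_k\big(\beta(x_k,y_k)-\beta(y_k,x_k)\big)\\
&\le K_G\lambda\sum_k\big(\|x_k\|_{L^2(\pi_1)}\|y_k\|_{L^2(\pi_2)}
+\|y_k\|_{L^2(\pi_1)}\|x_k\|_{L^2(\pi_2)}\big).
\end{align*}
Since $\sum_k(x_k^2+y_k^2)=1$, the last sum is at most $1$ by the
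Cauchy--Schwarz inequality.
\end{proof}

We let $U_t$ act on tuples componentwise.

\begin{proposition}[Vector-valued bound]\label{prop:vector}
If $H$ is admissible, then for all $n\ge1$, $\Psi\in(L^2)^n$ and $t\ge0$,
\[
\Phi(|U_t\Psi|)\le\Phi(|\Psi|)+K_G\lambda t.
\]
\end{proposition}

\begin{proof}
If $|\Psi|=a$ and $|\Psi'|=b$, then pointwise
\[
|w_a\Psi-w_b\Psi'|\le|w_a-w_b|\,a+|\Psi-\Psi'|
\le|\cG a-\cG b|+|a-b|+|\Psi-\Psi'|.
\]
So $\Psi\mapsto w_{|\Psi|}\Psi$ is continuous on $(L^2)^n$. By admissibility,
\eqref{eq:GT} therefore holds for every $\Psi\in D(H)^n$. For such $\Psi$, the
map $t\mapsto|U_t\Psi|$ is Lipschitz in $L^2$. The first inequality in
\eqref{eq:Taylor} then shows that $t\mapsto\Phi(|U_t\Psi|)$ is differentiable,
and that its derivative is the left-hand side of \eqref{eq:GT} for the tuple
$U_t\Psi$. This proves the claim on $D(H)^n$, and density gives the rest.
\end{proof}

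\section{From the value function to the minimal time}\label{sec:time}

\begin{proposition}[Existence of barriers]\label{prop:dual}
Let $H$ be admissible and assume that \eqref{eq:Sch} controls phases. Let $\tau$
be finite, with $0<\tau\le T_\eps(\psi_0,\psi_1)$, and let $0<T<\tau/K_G$. Then
there is a barrier of duration $T$ between $\psi_0$ and $\psi_1$ whose gap is at
least
\[
g:=\frac{\eps^2}{4}\Big(1-\frac{K_GT}{\tau}\Big).
\]
\end{proposition}

\begin{proof}
Let $\Phi$ and $\lambda$ be as in Section~\ref{sec:value}, so that
$g=\lambda(\tau-K_GT)$. Fix an integer $N\ge1$ and set
\[
\mathcal C:=\big\{(|\Psi|^2,|U_{T/N}\Psi|^2):\ n\ge1,\ \Psi\in(L^2)^n\big\}
\subset L^1\times L^1.
\]
This is a convex cone, because tuples can be concatenated. Take
$(\rho_j,\rho_j')\in\mathcal C$ for $1\le j\le N$, and put
$\rho_0':=|\psi_0|^2$ and $\rho_{N+1}:=|\psi_1|^2$. We follow
$\Phi(\sqrt{\,\cdot\,})$ along the chain
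$\rho_0',\rho_1,\rho_1',\dots,\rho_N',\rho_{N+1}$. By \eqref{eq:sep},
Proposition~\ref{prop:vector} and the second inequality in \eqref{eq:Taylor},
\[
\lambda\tau\le\Phi(\psi_1)-\Phi(\psi_0)
\le K_G\lambda T+\sum_{j=0}^N\int(\rho_{j+1}-\rho_j')^+.
\]
In other words, for every element of $\mathcal C^N$,
\[
\max_{0\le f_0,\dots,f_N\le1}\ \sum_{j=0}^N\int f_j(\rho_{j+1}-\rho_j')\ge g.
\]
The $(f_j)$ range over a convex weak$^*$ compact set, and the sum is affine and
continuous in each of the two groups of variables. By the minimax theorem
\cite{Sio58}, a single choice $(f_j^N)$ works for all of $\mathcal C^N$. After
rearranging, this reads
\[
\int f_N^N|\psi_1|^2-\int f_0^N|\psi_0|^2
+\sum_{j=1}^N\int\big(f_{j-1}^N\rho_j-f_j^N\rho_j'\big)\ge g.
\]
We first take all pairs equal to zero, and then multiply a single pair by a
large constant. This gives
\begin{equation}\label{eq:discrete}
\int f_N^N|\psi_1|^2-\int f_0^N|\psi_0|^2\ge g,\qquad
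U_{T/N}^*f_j^NU_{T/N}\le f_{j-1}^N\quad(1\le j\le N).
\end{equation}

For $t\in[0,T]$, let $f_t$ be the weak$^*$ limit of
$f^N_{\lfloor Nt/T\rfloor}$ along a fixed free ultrafilter on the integers. Then
$0\le f_t\le1$, and the gap is at least $g$. Let $s\le t$ and $h\in L^2$.
Iterating \eqref{eq:discrete} gives
\[
\int f^N_{\lfloor Nt/T\rfloor}|U_{r_N}h|^2
\le\int f^N_{\lfloor Ns/T\rfloor}|h|^2
\]
for some $r_N\to t-s$. Since $|U_{r_N}h|^2\to|U_{t-s}h|^2$ in $L^1$, we obtain
\eqref{eq:barrier} in the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
The inequalities $d_H\le\Theta_H\le T_{\min}$ are in Lemma~\ref{lem:barrier}.
For the other two, we may assume $T_\eps>0$. Let $\tau\in(0,T_\eps]$ be finite.
Proposition~\ref{prop:dual} gives $\Theta_H\ge\tau/K_G$. With $T=\tau/(2K_G)$,
it also gives a barrier with gap at least $\eps^2/8$, so
$d_H\ge\eps^2\tau/(16K_G)$ by Lemma~\ref{lem:barrier}. Letting $\tau\to T_\eps$
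proves \eqref{eq:main-d} and $T_\eps\le K_G\Theta_H$. The supremum over $\eps$
gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If a nonconstant $f$ has bounded commutator, then $d_H>0$ for some pair of
states. By Lemma~\ref{lem:barrier}, $T_{\min}>0$ for this pair and any
potentials. So (i) implies (ii). If (ii) holds, then $d_H=0$, and
\eqref{eq:main-d} gives (iii). Proposition~\ref{prop:one} shows that (iii)
implies (iv). Since $\mathcal W_X$ is nonempty, (iv) implies (i).
\end{proof}

\begin{remark}
Let $H$ be the adjacency matrix of a finite connected graph with degrees at most
$D$. The entries of $[H,f]$ are the differences of $f$ along edges, so
$\|[H,f]\|$ lies between the Lipschitz constant of $f$ and $D$ times that
constant. Let $\mathsf W$ be the Wasserstein distance of order one between
$|\psi_0|^2$ and $|\psi_1|^2$, for the graph metric. With control of the on-site
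energies, Theorem~\ref{thm:time} gives $T_{\min}\ge\mathsf W/D$ and
$T_\eps\le29\,\mathsf W/\eps^2$, whatever the size of the graph.
\end{remark}

\section{Local drifts and drifts of order greater than one}

\begin{proof}[Proof of Theorem~\ref{thm:local}\,{\rm(a)}]
We check condition (ii) of Theorem~\ref{thm:criterion}. Let $f$ be real and
bounded, with $B:=i[H,f]$ bounded. Then
$\|[H,e^{i\kappa f}]\|\le|\kappa|\,\|B\|$. By Fourier inversion, $\chi(f)$
preserves $D(H)$ for every $\chi\in C_c^\infty(\R)$. If $\chi_1,\chi_2$ are real
and $\chi_1\chi_2=0$, locality gives $\chi_2(f)B\chi_1(f)=0$. Passing to strong
limits, we get $\mathbf 1_{\{f>r\}}B\,\mathbf 1_{\{f<r\}}=0$ for every $r$. The
operator $B$ is self-adjoint, and $\{f=r\}$ is null for all but countably many
$r$. So $B$ commutes with $f$.

For $h\in D(H)$, differentiation in $\kappa$ now gives
\[
\langle He^{i\kappa f}h,e^{i\kappa f}h\rangle
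=\langle Hh,h\rangle+\kappa\langle Bh,h\rangle,\qquad\kappa\in\R.
\]
Since $H$ is bounded from below, $B=0$. Hence $f$ and its spectral projections
commute with $(U_t)$, and $f$ is constant by irreducibility.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}\,{\rm(b)}]
We may assume $\sigma\le1$. Suppose that $T_\eps(\psi_0,\psi_1)>0$, and let
$\Phi$ be as in Section~\ref{sec:value}, where $H$ was not assumed to be real.

Let $0\le a\in C_c^\infty(X)$ and $w=w_a$. We claim that $w$ is locally constant
on $\{a>0\}$. Let $\Omega$ be a small coordinate ball. Let $\chi$ be a cutoff
which equals $1$ near $\overline\Omega$ and is supported in the intersection of
the chart with $\{a>0\}$. By the closed graph theorem, multiplication by
$\chi/a$ is bounded from $\cQ$ to $H^\sigma$. So Lemma~\ref{lem:energy} gives
$\|\chi e^{i\kappa w}\|_{H^\sigma}^2\le C\kappa$ for $\kappa\ge1$. Writing
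$\delta_yw(x):=w(x+y)-w(x)$, we deduce, for small $y$,
\[
\int_\Omega\big(1-\cos(\kappa\,\delta_yw)\big)\,dx
\le C\min\{1,\kappa|y|^{2\sigma}\},\qquad\kappa\ge1.
\]
For $|r|\le1$, a change of variables shows that
$|r|\le C\int_1^\infty(1-\cos\kappa r)\kappa^{-2}\,d\kappa$. Therefore
\[
\int_\Omega|\delta_yw|\,dx\le C|y|^{2\sigma}\big(1+\big|\log|y|\big|\big)=o(|y|).
\]
So $\nabla w=0$ on $\Omega$ in the sense of distributions, which proves the
claim.

Let $a_0,a_1\in C_c^\infty(X)\cap\S_X$ be nonnegative, and suppose that
$\{a_0>0\}=\{a_1>0\}$ is connected. Let $a_r$ be the normalization of
$(1-r)a_0+ra_1$. By the claim, $\cG a_r$ is a constant multiple of $a_r$, hence
orthogonal to $\partial_ra_r$. Thus $\Phi(a_0)=\Phi(a_1)$.

Such pairs approximate $(|\psi_0|,|\psi_1|)$. Indeed, approximate both moduli by
nonnegative test functions. Then add to each a small multiple of a nonnegative
test function whose positivity set is connected and contains both supports, and
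normalize. By continuity $\Phi(\psi_0)=\Phi(\psi_1)$, which contradicts
\eqref{eq:sep}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Phases are controlled by Proposition~\ref{prop:one}. Adding $V$ affects neither
the hypotheses of Theorem~\ref{thm:local} nor the commutators, so we take $V=0$.

In case (a), the drift is irreducible by assumption and admissible by
Proposition~\ref{prop:admissible}. We check that it is local in our sense. If
$h\in\cQ\cap C_c(X)$ is real, then $(h-\delta)^+$ and $(h+\delta)^-$ have
disjoint compact supports, so they are $\cE$-orthogonal. We let $\delta\to0$,
and use regularity and the continuity of truncations in $\cQ$
\cite[Section~1.4]{FOT11}. This gives $\cE(h^+,h^-)=0$ for every real
$h\in\cQ$. Splitting real and imaginary parts into positive and negative parts,
we get $\cE(h,h')=0$ whenever $hh'=0$. So Theorem~\ref{thm:local}(a) applies.

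In cases (b) and (c), we have $C_c^\infty\subset\cQ\subset H^1_{\rm loc}$ and
$\cQ=H^\sigma$ respectively, so Theorem~\ref{thm:local}(b) applies. Finally,
$(-\Delta_g)^\sigma$ is a pseudodifferential operator of order $2\sigma$
\cite{See67}. For $\sigma\le1/2$, its commutator with any smooth function is
bounded, and Lemma~\ref{lem:barrier} excludes $L^2$-STAC.
\end{proof}

\appendix

\section{Admissible drifts and the best constant}

\subsection{Sufficient conditions for admissibility}

\begin{proposition}\label{prop:admissible}
A real drift $H$ is admissible in each of the following cases.
\begin{enumerate}[\rm(a)]
\item The semigroup $e^{-tH}$ preserves positivity.
\item $X$ is a manifold and $C_c^\infty(X)$ is a core for $H$.
\item $H$ differs from an admissible drift by a bounded operator.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We show that every $\Psi=(h_1,\dots,h_n)=aZ\in\cQ^n$ is tame. The
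nonnegative forms $\cE_s(\phi):=s^{-1}\langle(1-e^{-sA})\phi,\phi\rangle$
increase to $\cE(\phi)$ as $s\downarrow0$. The set function
$(E,E')\mapsto s^{-1}\langle e^{-sA}(\mathbf 1_Ea),\mathbf 1_{E'}a\rangle$ is a
finite positive symmetric bimeasure. Since $X$ is Polish, it defines a measure
$m_s$ on $X\times X$. For every measurable $Y:X\to\Sigma_p$, expanding the
square gives
\[
\sum_{k=1}^p\cE_s(Y_ka)=\cE_s(a)+\frac12\iint|Y(x)-Y(y)|^2\,dm_s(x,y).
\]
Let $F:\Sigma_n\to\Sigma_1$ be $L$-Lipschitz, with $L\ge1$. Comparing $Y=F(Z)$
with $Y=Z$, we get $\cE_s(F(Z)a)\le L^2\sum_k\cE(h_k)$, so $F(Z)a\in\cQ$. Every
smooth $F$ is a linear combination of four such functions.

(b) It suffices to treat $\Psi\in C_c^\infty(X)^n$. Let
$0\le\chi\in C_c^\infty(X)$ be positive on the support of $\Psi$, and write
$(\Psi,\delta\chi)=aZ$. For smooth $F$, the function $F(Z)a$ is smooth on
$\{\chi>0\}$ and equals $\delta F(0,1)\chi$ off the support of $\Psi$. So it
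belongs to $C_c^\infty(X)$. Thus $(\Psi,\delta\chi)$ is tame, and it tends to
$(\Psi,0)$ as $\delta\downarrow0$.

(c) A bounded perturbation changes neither $\cQ$ nor $D(H)$ and its topology.
\end{proof}

We do not know whether Theorem~\ref{thm:time} holds for every real semibounded
drift.

\subsection{A lower bound for the constant}
We adapt the Gaussian example which gives Grothendieck's bound $K_G\ge\pi/2$;
see \cite{Pis12}.

\begin{proposition}\label{prop:sharp}
In \eqref{eq:main}, $K_G$ cannot be replaced by a constant smaller than $4/\pi$.
\end{proposition}

\begin{proof}
Let $X$ consist of two copies of $\R^n$, each with the standard Gaussian
measure. Let $P$ be the orthogonal projection onto the complex linear forms, and
set $H(\phi_1,\phi_2):=(P\phi_2,P\phi_1)$. This drift is real with $\|H\|=1$,
hence admissible. Let $b(x):=|x|/\sqrt n$, so that $\|b\|=1$ and $\|b-1\|\to0$
as $n\to\infty$. With $\theta_t:=\pi/4+t$, put
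\[
\psi^t:=(b\cos\theta_t,\ b\sin\theta_t),\qquad
h_k(t):=n^{-1/2}x_k\,(\cos\theta_t,\ -i\sin\theta_t).
\]
Then $h_k(t)=U_th_k(0)$ and $\sum_k|h_k(t)|^2=|\psi^t|^2$. If $(f_s)$ were a
barrier of duration $T\ge t$ between $\psi^0$ and $\psi^t$, we would have
$\int f_T|\psi^t|^2\le\int f_t|\psi^t|^2\le\int f_0|\psi^0|^2$, which is
impossible. So $\Theta_H(\psi^0,\psi^t)\le t$.

Let $\ell$ be a complex linear form with $\|\ell\|=1$. In suitable orthonormal
coordinates, $|\ell|^2=rx_1^2+(1-r)x_2^2$ with $r\in[0,1]$. The integral of
$|\ell|$ is concave in $r$ and symmetric about $1/2$. It is therefore at most
its value $\sqrt\pi/2$ at $r=1/2$.

Now let $(\phi_1,\phi_2)$ be any controlled solution starting from $\psi^0$.
Duhamel's formula, with the drift as the perturbation, gives
$\||\phi_j(s)|-b/\sqrt2\|\le s$. Hence
\[
\|P\phi_j(s)\|\le\sup_\ell\int|\phi_j(s)|\,|\ell|\le\sqrt{\pi/8}+\|b-1\|+s,
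\]
and so
\[
\frac{d}{ds}\|\phi_2\|^2\le2\|P\phi_1\|\,\|P\phi_2\|
\le2\big(\sqrt{\pi/8}+\|b-1\|+s\big)^2.
\]
Between $\psi^0$ and $\psi^t$, the mass of the second component increases by
$\frac12\sin2t$. It follows that $T_{\min}(\psi^0,\psi^t)\ge(4/\pi-o(1))\,t$ as
$t\to0$ and $n\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC06} A.~Agrachev and T.~Chambrion, \emph{An estimation of the
controllability time for single-input systems on compact Lie groups}, ESAIM
Control Optim. Calc. Var. 12 (2006).

\bibitem{BSS03} H.~Barnum, M.~Saks and M.~Szegedy, \emph{Quantum query
complexity and semi-definite programming}, Proc. 18th IEEE Conference on
Computational Complexity, 2003.

\bibitem{BCT14} K.~Beauchard, J.-M.~Coron and H.~Teismann, \emph{Minimal time
for the bilinear control of Schr\"odinger equations}, Systems Control Lett. 71
(2014).

\bibitem{BP25} K.~Beauchard and E.~Pozzoli, \emph{Small-time approximate
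controllability of bilinear Schr\"odinger equations and diffeomorphisms},
arXiv:2410.02383.

\bibitem{BY23} A.~Belovs and D.~Yolcu, \emph{One-way ticket to Las Vegas and the
quantum adversary}, preprint, 2023.

\bibitem{BCS13} U.~Boscain, T.~Chambrion and M.~Sigalotti, \emph{On some open
questions in bilinear quantum control}, arXiv:1304.7181.

\bibitem{BCC12} N.~Boussa\"id, M.~Caponigro and T.~Chambrion, \emph{Small time
reachable set of bilinear quantum systems}, arXiv:1207.1958.

\bibitem{BR87} O.~Bratteli and D.~W.~Robinson, \emph{Operator Algebras and
Quantum Statistical Mechanics 1}, 2nd ed., Springer, 1987.

\bibitem{BDP26a} R.~Buffe, A.~Duca and H.~Parada, \emph{Bilinear controllability
for the linear KdV--Schr\"odinger equation}, arXiv:2604.12445.

\bibitem{BDP26} R.~Buffe, A.~Duca and H.~Parada, \emph{Saturating spaces for the
squared-gradient nonlinearity on compact Riemannian manifolds via Nash
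embeddings}, arXiv:2610.29952.

\bibitem{CMSB09} T.~Chambrion, P.~Mason, M.~Sigalotti and U.~Boscain,
\emph{Controllability of the discrete-spectrum Schr\"odinger equation driven by
an external field}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{CP23} T.~Chambrion and E.~Pozzoli, \emph{Small-time bilinear control of
Schr\"odinger equations with application to rotating linear molecules},
Automatica 153 (2023).

\bibitem{Con89} A.~Connes, \emph{Compact metric spaces, Fredholm modules, and
hyperfiniteness}, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem{DN25} A.~Duca and V.~Nersesyan, \emph{Bilinear control and growth of
Sobolev norms for the nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 27
(2025).

\bibitem{FOT11} M.~Fukushima, Y.~Oshima and M.~Takeda, \emph{Dirichlet Forms and
Symmetric Markov Processes}, 2nd ed., de Gruyter, 2011.

\bibitem{HSS99} W.~Hunziker, I.~M.~Sigal and A.~Soffer, \emph{Minimal escape
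velocities}, Comm. Partial Differential Equations 24 (1999).

\bibitem{Kau67} R.~Kaufman, \emph{A functional method for linear sets}, Israel
J. Math. 5 (1967).

\bibitem{KMP26} B.~Kazandjian, O.~Mohsen and E.~Pozzoli, \emph{The Lie algebra
generated by gradient vector fields}, arXiv:2607.26890.

\bibitem{LMRSS11} T.~Lee, R.~Mittal, B.~W.~Reichardt, R.~\v{S}palek and
M.~Szegedy, \emph{Quantum query complexity of state conversion},
arXiv:1011.3020.

\bibitem{MT45} L.~Mandelstam and I.~Tamm, \emph{The uncertainty relation between
energy and time in non-relativistic quantum mechanics}, J. Phys. (USSR) 9
(1945).

\bibitem{Mor65} J.-J.~Moreau, \emph{Proximit\'e et dualit\'e dans un espace
hilbertien}, Bull. Soc. Math. France 93 (1965).

\bibitem{Par26} H.~Parada, \emph{Small-time approximate controllability of
bilinear Schr\"odinger equations on compact normal homogeneous spaces},
arXiv:2610.29940.

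\bibitem{Pis12} G.~Pisier, \emph{Grothendieck's theorem, past and present},
Bull. Amer. Math. Soc. 49 (2012).

\bibitem{Poz26} E.~Pozzoli, \emph{Approximate controllability in small times of
bilinear Schr\"odinger equations with magnetic drift}, arXiv:2605.23665.

\bibitem{See67} R.~T.~Seeley, \emph{Complex powers of an elliptic operator},
Proc. Sympos. Pure Math. 10, Amer. Math. Soc., 1967.

\bibitem{Sio58} M.~Sion, \emph{On general minimax theorems}, Pacific J. Math. 8
(1958).

\bibitem{WB25} M.~Wiedmann and D.~Burgarth, \emph{Quantum speed limits from
symmetries in quantum control}, arXiv:2506.10069.

\bibitem{Yol22} D.~Yolcu, \emph{The adversary bound revisited: from optimal
query algorithms to optimal control}, arXiv:2211.16293.

\end{thebibliography}

\end{document}
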